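\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ord}{ord}

\title[Box truncations and integral points]{Box truncations and integral points on the complement of $n+1$ divisors with a common point}
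\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the degeneracy of integral points predicted by Lang and Vojta for complements of $n+1$ hypersurfaces in $\PP^n$ with a common point. The only assumption is that any $n$ of the hypersurfaces meet in a finite set which is not contained in the remaining one. Degrees, singularities, and orders of contact are arbitrary, and the result extends to linearly equivalent divisors on any projective variety.

The proof rests on a decomposition theorem for finite covers of $\Gm^n$. At rational points lying over $S$-units, the counting function of an ideal on a cover of degree $d$ is asymptotically $1/d$ times the counting function of its norm. We obtain this by comparing monomial bases of finite truncations of a module over the Laurent polynomial ring.

There are two further consequences. Integral points are not Zariski dense on a generically finite cover of $\Gm^n$ which fails to be proper along a divisor with $n$-dimensional Newton polytope. An irreducible equation with linear recurrences as coefficients can have infinitely many integral solutions only if its leading coefficient has a single characteristic root; no dominant root is assumed.
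\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $K$ be a number field, let $S$ be a finite set of places containing the archimedean ones, and let $O_S$ be the ring of $S$-integers. A set of rational points on a variety $U/K$ is \emph{$S$-integral} if it is contained in $\mathcal U(O_S)$ for some separated model $\mathcal U$ of finite type over $O_S$. The Lang--Vojta conjecture \cite{Vojta} predicts that no such set is Zariski dense when $U$ is of log general type.

For the complement of at least $n+2$ distinct irreducible hypersurfaces in $\PP^n$, this follows from the theory of unit equations \cite[Chapter~2]{Vojta}. With $n+1$ hypersurfaces one has only $n$ independent units. They typically define a dominant map to $\Gm^n$, so they satisfy no equation. For hypersurfaces in general position the problem is open already for two lines and a conic in $\PP^2$.

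More is known when the $n+1$ divisors have a common point. Corvaja and Zannier \cite{CZ06} treated special configurations on surfaces. Huang, Levin, and Xiao \cite{HLX} treated three curves on a surface under numerical bounds on their local intersection multiplicities. Wang and Xiao \cite{WX} obtained results in higher dimension under transversality or local numerical conditions. Our first theorem requires no such conditions.

\begin{theorem}\label{thm:main}
Let $X$ be a geometrically integral projective variety of dimension $n\ge1$ over $K$. Let $D_0,\dots,D_n$ be effective Cartier divisors on $X$ which have linearly equivalent positive multiples. Suppose that there are points $P,Q_0,\dots,Q_n\in X(\overline K)$ such that, for every $j$,
\[
P\text{ and }Q_j\text{ are isolated points of }\bigcap_{i\ne j}D_i,
\qquad P\in D_j,\qquad Q_j\notin D_j.
\]
Then no set of $S$-integral points on $X\setminus(D_0\cup\dots\cup D_n)$ is Zariski dense.
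\end{theorem}

The theorem applies to any $n+1$ hypersurfaces in $\PP^n$ with a common point, provided that any $n$ of them meet in a finite set not contained in the remaining one. General hypersurfaces of prescribed degrees through a given point have this property if at most $n-1$ of them are hyperplanes. The statement becomes false if a single one of the points $Q_j$ is omitted (Remark~\ref{rem:sharp}). It does not contain all of \cite{HLX}, where numerical equivalence of the divisors is allowed, and it leaves the case of general position open.

The main ingredient is a statement about arbitrary finite covers of a torus. Normalize the absolute values of $K$ so that the product formula holds and $h(y)=\sum_v\log\max_i|y_i|_v$ is the absolute logarithmic height of a projective point. For $u\in\Gm^n(K)$ write $h(u)=h(1:u_1:\dots:u_n)$. For $y_1,\dots,y_s\in K$, not all zero, put
\[
N_S(y_1,\dots,y_s):=-\sum_{v\notin S}\log\max_i|y_i|_v .
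\]
For integers this is the logarithm of the prime-to-$S$ part of the greatest common divisor.

\begin{theorem}[Decomposition at $S$-unit points]\label{thm:decomposition}
Let $Y$ be a normal integral $K$-variety and $\pi:Y\to\Gm^n$ a finite surjective morphism of degree $d$, where $n\ge1$. Let $f_1,\dots,f_s$ be nonzero regular functions on $Y$. Let $a$ be a Laurent polynomial whose divisor on $\Gm^n$ is $\pi_*(\min_i\operatorname{div}f_i)$. For every $\varepsilon>0$ there is a proper closed subset $Z\subset Y$ such that
\[
\Bigl|N_S\bigl(f_1(x),\dots,f_s(x)\bigr)-\frac1d\,N_S\bigl(a(\pi(x))\bigr)\Bigr|
\le\varepsilon\,h(\pi(x))
\]
for all $x\in Y(K)\setminus Z$ with $\pi(x)\in(O_S^\times)^n$.
\end{theorem}

For curves, statements of this kind go back to Weil's decomposition theorem; see \cite{Bombieri}. There they reflect the fact that divisors of equal degree have asymptotically equal heights. In higher dimension the components of the preimage of a divisor need not be numerically proportional, and that argument is unavailable. For $d=1$, Theorem~\ref{thm:decomposition} is the prime-to-$S$ part of the greatest common divisor bound of Levin \cite{Levin}, which extends \cite{BCZ,CZ05}.

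We give two more applications. Corollary~\ref{cor:nonproper} proves that integral points are not dense on a generically finite cover of $\Gm^n$ which is non-proper along a divisor with $n$-dimensional Newton polytope. Corollary~\ref{cor:recurrences} concerns irreducible equations
\[
A_0(k)\,t^d+A_1(k)\,t^{d-1}+\dots+A_d(k)=0
\]
whose coefficients are linear recurrences. It determines the growth of the denominator of a rational solution $t$, and it shows that infinitely many integral solutions can exist only if $A_0$ has a single characteristic root.

\subsection*{Method of proof}
As in the work of Corvaja and Zannier \cite{CZ04}, we apply the Subspace Theorem to a finite-dimensional space of functions, with a different basis at each place of $S$. Our space is a truncation of a module $M$ over the Laurent polynomial ring: the exponents are restricted to a large box. Most of the space lies in a free submodule $L$, where the contributions of the monomials cancel by the product formula.

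The quotient $M/L$ accounts for a negligible proportion of the dimension. At each place, however, it has a monomial basis lying along the most favorable side of the box, and the total gain is proportional to the volume of the box. Monomial bases of quotients were used by Levin \cite{Levin} for ideals of codimension two. Here the quotient is supported in codimension one, and the gain measures the index of $L$ in $M$. Taking for $M$ high powers of a fractional ideal removes the dependence on $L$.

The same truncations show that, at each place of $S$, only one branch of the cover lies over the direction in which the points go to infinity. This is a valuation-theoretic form of the dominant root argument of \cite{CZ02b}. In Theorem~\ref{thm:main}, blowing up the common point produces either a second branch or a divisor which the integral points avoid, and both are impossible.

\subsection*{Organization of the paper}
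Section~\ref{sec:main-proof} develops the truncation argument and proves Theorem~\ref{thm:main}. Section~\ref{sec:covers} deduces Theorem~\ref{thm:decomposition} and treats non-proper covers. Section~\ref{sec:recurrences} contains the application to linear recurrences.

\section{Truncation proof of Theorem~\ref{thm:main}}
\label{sec:main-proof}

\subsection{Limit valuations}\label{sec:limits}

Fix $m\ge0$ and $n\ge1$, and set
\[
R:=K[z_1,\dots,z_m,u_1^{\pm1},\dots,u_n^{\pm1}],\qquad F_0:=\operatorname{Frac}R.
\]
The variables $z_i$ are needed only in Section~\ref{sec:recurrences}. Let $F/F_0$ be a field extension of degree $d$, let $\OO$ be the integral closure of $R$ in $F$, and put $Y=\operatorname{Spec}\OO$. The ring $R$ is factorial and $\OO$ is a finite $R$-module.

We consider a sequence $x_j\in Y(K)$ with the following properties.
\begin{enumerate}
\item[(a)] It is \emph{generic}: each nonzero element of $\OO$ vanishes at $x_j$ for only finitely many $j$.
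\item[(b)] One has $u_i(x_j)\in O_S^\times$ and $z_i(x_j)\in O_S$.
\item[(c)] The heights $h_j:=h(u(x_j))$ tend to infinity, and $h(z_i(x_j))=o(h_j)$.
\end{enumerate}
Every Zariski dense subset of $Y(K)$ contains a generic sequence, because $\OO$ is countable. If $m=0$, then (c) follows from (a) by Northcott's theorem.

Let $f\in F^\times$. For large $j$ the value $f(x_j)$ is defined and nonzero. It is a root of a nonzero polynomial of bounded degree and height $O(h_j)$, so it has height $O(h_j)$. Since $F$ is countable, we may pass to a subsequence along which all the limits
\begin{align*}
\nu_v(f)&:=\lim_j\frac{-\log|f(x_j)|_v}{h_j}\qquad(v\in S),\\
N(f_1,\dots,f_s)&:=\lim_j\frac{N_S(f_1(x_j),\dots,f_s(x_j))}{h_j}
\end{align*}
exist. We call such a sequence \emph{admissible}, and we fix one. This passage to the limit is in the spirit of \cite{RR}.

Each $\nu_v$ is a real valuation of $F$, trivial on $K$. This holds also for archimedean $v$, since $(\log2)/h_j\to0$. The product formula and the definition of $h_j$ give
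\begin{equation}\label{eq:product}
N(f)=-\sum_{v\in S}\nu_v(f),
\qquad
\sum_{v\in S}\min\bigl(0,\nu_v(u_1),\dots,\nu_v(u_n)\bigr)=-1.
\end{equation}

For $f\in\OO$ there is a nonzero $c\in O_S$ such that $cf$ is integral over $O_S[z,u^{\pm1}]$. Then $cf(x_j)\in O_S$ for all $j$. It follows that $N(f_1,\dots,f_s)$ depends only on the module $M=Rf_1+\dots+Rf_s$, and we denote it by $N(M)$. For nonzero finitely generated $R$-submodules of $F$ we have
\begin{equation}\label{eq:N-rules}
\begin{gathered}
N(MM')=N(M)+N(M'),\qquad N(\OO)=0,\\
M\subset M'\ \Longrightarrow\ N(M)\ge N(M').
\end{gathered}
\end{equation}

Write $\mathbf m^e$ for the monomial of $R$ with exponent $e\in\Z_{\ge0}^m\times\Z^n$. Let $w_v$ be the linear form on $\R^{m+n}$ with $w_v(e)=\nu_v(\mathbf m^e)$. By (b) and (c),
\begin{equation}\label{eq:balanced}
\sum_{v\in S}w_v=0.
\end{equation}

The argument now proceeds in four steps. We restate the Subspace Theorem in terms of $\nu_v$ and $N$. We apply it to truncated modules in order to compute $N$ on all ideals. We then show that $\nu_v$ is determined by $w_v$. Finally we apply both results to the exceptional divisor over $P$.

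\subsection{The Subspace Theorem}

We use the theorem of Schmidt and Schlickewei in the following form \cite[Theorem~7.2.2]{BG}. For each $v\in S$ let $\ell_{v,1},\dots,\ell_{v,r}$ be linearly independent linear forms on $K^r$, and let $\varepsilon>0$. Put $\|y\|_v=\max_i|y_i|_v$. Then all $y\in K^r$ outside a finite union of proper subspaces satisfy
\begin{equation}\label{eq:subspace}
\sum_{v\in S}\sum_{i=1}^r\log\frac{\|y\|_v}{|\ell_{v,i}(y)|_v}\le(r+\varepsilon)\,h(y).
\end{equation}

\begin{lemma}\label{lem:subspace}
Let $M\subset F$ be a finitely generated $R$-module and $V\subset M$ a $K$-subspace of finite dimension $r\ge1$. For each $v\in S$ let $\mathcal B_v$ be a basis of $V$. Then
\[
\sum_{v\in S}\sum_{f\in\mathcal B_v}\nu_v(f)+rN(M)\le0.
\]
\end{lemma}

\begin{proof}
Fix a basis $f_1,\dots,f_r$ of $V$ and put $y_j=(f_1(x_j),\dots,f_r(x_j))$. By genericity, a proper subspace of $K^r$ contains $y_j$ for only finitely many $j$. The elements of $\mathcal B_v$ are independent linear forms in $f_1,\dots,f_r$. For large $j$, inequality \eqref{eq:subspace} therefore reads
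\[
-\sum_{v\in S}\sum_{f\in\mathcal B_v}\log|f(x_j)|_v+rN_S(y_j)\le\varepsilon\,h(y_j).
\]
Divide by $h_j$, let $j\to\infty$, and then let $\varepsilon\to0$. Since $h(y_j)=O(h_j)$ and $N(f_1,\dots,f_r)\ge N(M)$, the lemma follows.
\end{proof}

\subsection{Monomial bases of a truncated quotient}

For $k\ge0$ let $B_k$ be the set of $e\in\Z_{\ge0}^m\times\Z^n$ with $\max_i|e_i|\le k$. Let $R_k$ be the span of the corresponding monomials. For fixed $c$ we have $|B_{k+c}|/|B_k|\to1$ as $k\to\infty$.

For $v\in S$ order $\Z^{m+n}$ by the value of $w_v$, breaking ties lexicographically. This total order, which we call the \emph{$v$-order}, is invariant under translation.

\begin{lemma}\label{lem:quotient}
Let $0\ne b\in R$. For every $k$ there are a subspace $W_k\subset R$ and finite sets of exponents $C_{k,v}$, $v\in S$, with the following properties.
\begin{enumerate}
\item[(i)] $W_k\cap bR=bR_k$.
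\item[(ii)] For each $v$, the monomials $\mathbf m^e$ with $e\in C_{k,v}$ lie in $W_k$ and form a basis of $W_k/bR_k$. The dimension of this quotient is $o(|B_k|)$.
\item[(iii)] $\sum_{v\in S}\sum_{e\in C_{k,v}}w_v(e)\ge|B_k|\,N(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Newt(b)$ be the Newton polytope of $b$. Let $B_k'$ be the set of lattice points of $\conv(B_k)+\Newt(b)$, and let $W_k$ be the span of the corresponding monomials. Clearly $bR_k\subset W_k$. Conversely, if $0\ne bq\in W_k$, then
\[
\Newt(q)+\Newt(b)\subset\conv(B_k)+\Newt(b).
\]
Comparing support functions gives $\Newt(q)\subset\conv(B_k)$. This proves (i).

Let $e_v$ be the least exponent of $b$ in the $v$-order, and put
\[
C_{k,v}:=B_k'\setminus(B_k+e_v).
\]
The least exponent of a nonzero element of $bR_k$ lies in $B_k+e_v$. Hence the monomials indexed by $C_{k,v}$ are independent modulo $bR_k$. Their number is $|B_k'|-|B_k|=\dim W_k/bR_k$. This is $o(|B_k|)$, since $B_k'\subset B_{k+c}$ if $b\in R_c$. This proves (ii).

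By \eqref{eq:balanced}, a set of exponents which does not depend on $v$ has total weight zero. Therefore
\[
\sum_{v\in S}\sum_{e\in C_{k,v}}w_v(e)=-|B_k|\sum_{v\in S}w_v(e_v).
\]
Since $w_v(e_v)\le\nu_v(b)$, assertion (iii) follows from \eqref{eq:product}.
\end{proof}

\subsection{Comparison of the bases}

Fix a basis $g_1,\dots,g_d\in\OO$ of $F$ over $F_0$, and put
\[
L:=Rg_1\oplus\dots\oplus Rg_d,\qquad L_k:=R_kg_1\oplus\dots\oplus R_kg_d,
\qquad C_0:=\sum_{l=1}^dN(g_l).
\]
For a finitely generated $R$-module $M$ with $L\subset M\subset F$, define
\[
[M:L]:=\prod_p p^{\operatorname{length}(M/L)_{(p)}}\in R .
\]
Here $p$ runs over the primes of $R$ up to units, and the length is taken over $R_{(p)}$. The index is defined up to a unit, which does not affect $N$.

\begin{proposition}\label{prop:index}
For every such $M$ one has
\[
N([M:L])+d\,N(M)\le C_0.
\]
\end{proposition}

\begin{proof}
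Choose a nonzero nonunit $a\in R$ with $aM\subset L$. Let $R'$ be the localization of $R$ at the set of elements coprime to $a$. It is a principal ideal domain. The module $M/L$ embeds in $(R/aR)^d$, on which the elements coprime to $a$ act injectively. Hence $M/L$ embeds in $(M/L)\otimes R'$.

Write $(M/L)\otimes R'$ as a direct sum of cyclic modules $R'/b_iR'$, $1\le i\le s$. We may take each $b_i$ to be a product of prime factors of $a$, and each generator to be the class of some $f_i\in M$. Then $b_1\cdots b_s=[M:L]$ up to a unit. Moreover, for $q_1,\dots,q_s\in R$,
\begin{equation}\label{eq:relations}
q_1f_1+\dots+q_sf_s\in L
\quad\Longleftrightarrow\quad
q_i\in b_iR\ \text{ for all }i.
\end{equation}

Choose $c$ with $b_if_i\in L_c$ for all $i$. Let $W_k^{(i)}$ and $C_{k,v}^{(i)}$ be given by Lemma~\ref{lem:quotient} for $b_i$, and set
\[
V_k:=L_{k+c}+W_k^{(1)}f_1+\dots+W_k^{(s)}f_s\subset M.
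\]
For $v\in S$ let $\mathcal B_v$ consist of the elements
\[
\mathbf m^eg_l\quad(e\in B_{k+c},\ 1\le l\le d),
\qquad
\mathbf m^ef_i\quad(e\in C_{k,v}^{(i)},\ 1\le i\le s).
\]
They span $V_k$, by Lemma~\ref{lem:quotient}(ii) and the inclusions $b_iR_kf_i\subset L_{k+c}$. They are also independent. Indeed, in a linear relation the coefficient of $f_i$ lies in $W_k^{(i)}\cap b_iR=b_iR_k$ by \eqref{eq:relations}. It therefore vanishes by Lemma~\ref{lem:quotient}(ii), and what remains is a relation in the free module $L$.

Thus $\dim V_k=d|B_k|+o(|B_k|)$. By \eqref{eq:product}, \eqref{eq:balanced}, and Lemma~\ref{lem:quotient}(iii),
\[
\sum_{v\in S}\sum_{f\in\mathcal B_v}\nu_v(f)
\ge-|B_{k+c}|\,C_0+|B_k|\sum_{i=1}^sN(b_i)+o(|B_k|).
\]
The error term contains the values $\nu_v(f_i)$, each of which occurs $o(|B_k|)$ times. Apply Lemma~\ref{lem:subspace}, divide by $|B_k|$, and let $k\to\infty$.
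\end{proof}

Let $\fa$ be a nonzero fractional ideal of $\OO$. Its norm is the element of $F_0^\times/R^\times$ given by
\[
\Nm\fa:=\prod_p\prod_{\fp\mid p}p^{\,f(\fp/p)\ord_{\fp}(\fa)},
\]
where $f(\fp/p)$ is the residue degree. The norm is multiplicative, and $\Nm(a\OO)=a^d$ for $a\in F_0^\times$.

\begin{proposition}\label{prop:norm}
For every nonzero fractional ideal $\fa$ of $\OO$,
\[
d\,N(\fa)=N(\Nm\fa).
\]
\end{proposition}

\begin{proof}
Suppose first that $\fa\supset\OO$. Each $\OO\otimes R_{(p)}$ is a Dedekind domain, so $[\fa^k:L]=(\Nm\fa)^{-k}[\OO:L]$. Proposition~\ref{prop:index} for $M=\fa^k$ gives
\[
k\bigl(d\,N(\fa)-N(\Nm\fa)\bigr)\le C_0-N([\OO:L]).
\]
Letting $k\to\infty$, we obtain
\begin{equation}\label{eq:upper}
d\,N(\fa)\le N(\Nm\fa).
\end{equation}
Multiplying $\fa$ by an element of $F_0^\times$ changes both sides of \eqref{eq:upper} by the same amount. Every nonzero fractional ideal contains a nonzero $a\in R$, and then $a^{-1}\fa\supset\OO$. Hence \eqref{eq:upper} holds for all $\fa$.

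Now put $\fa'=\{f\in F:f\fa\subset\OO\}$. Localizing at the primes $p$ shows that $\Nm\fa'=(\Nm\fa)^{-1}$. Since $\fa\fa'\subset\OO$, the rules \eqref{eq:N-rules} give $N(\fa)+N(\fa')\ge0$. Applying \eqref{eq:upper} to $\fa'$, we find
\[
d\,N(\fa)\ge-d\,N(\fa')\ge N(\Nm\fa).\qedhere
\]
\end{proof}

\subsection{Uniqueness of the branch at infinity}

Let $\omega_v$ be the monomial valuation of $F_0$ with weights $w_v$. It is defined on $R$ by
\[
\omega_v\Bigl(\sum_ec_e\mathbf m^e\Bigr):=\min\{w_v(e):c_e\ne0\}.
\]
For $d=1$ the next proposition is a form of the classical lower bound for sums of $S$-units \cite{Evertse}.

\begin{proposition}\label{prop:unique}
For every $v\in S$, the valuation $\nu_v$ extends $\omega_v$. It is the only real valuation of $F$ which does so.
\end{proposition}

\begin{proof}
Fix $v$. For $0\ne\rho=\sum_lq_lg_l\in L$ put $\mu(\rho)=\min_l\omega_v(q_l)$. We claim that
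\begin{equation}\label{eq:norm-bound}
\nu_v(\rho)\le\mu(\rho)+C_0+\max_l\nu_v(g_l).
\end{equation}

Choose $c$ with $\rho\in L_c$. Order the elements $\mathbf m^eg_l$ by the $v$-order on $e$ and then by $l$. Let $\mathbf m^{e_0}g_{l_0}$ be the least one occurring in $\rho$, so that $w_v(e_0)=\mu(\rho)$. At the places of $S\setminus\{v\}$ use the basis $\{\mathbf m^eg_l\}$ of $L_{k+c}$. At $v$ modify this basis by replacing $\mathbf m^{e+e_0}g_{l_0}$ with $\mathbf m^e\rho$ for every $e\in B_k$. The modification is triangular with nonzero diagonal, so it yields a basis. Lemma~\ref{lem:subspace} with $M=\OO$ gives
\[
-|B_{k+c}|\,C_0+|B_k|\bigl(\nu_v(\rho)-\mu(\rho)-\nu_v(g_{l_0})\bigr)\le0.
\]
Letting $k\to\infty$ proves \eqref{eq:norm-bound}.

Let $0\ne q\in R$. Applying \eqref{eq:norm-bound} to $q^kg_1$ and letting $k\to\infty$ gives $\nu_v(q)\le\omega_v(q)$. The reverse inequality is the ultrametric inequality. Thus $\nu_v$ extends $\omega_v$.

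Let $\nu'$ be any extension of $\omega_v$. Then $\nu'(\rho)\ge\mu(\rho)+\min_l\nu'(g_l)$, so $\nu'-\nu_v$ is bounded below on $L\setminus\{0\}$. It vanishes on $F_0^\times$, and every element of $F^\times$ has a multiple in $L$ by an element of $F_0^\times$. Hence $\nu'-\nu_v$ is a homomorphism $F^\times\to\R$ which is bounded below. It must be zero.
\end{proof}

\subsection{Divisors avoided by integral points}\label{sec:missing}

From now until the end of Section~\ref{sec:covers} we take $m=0$. Let $U$ be an integral $K$-variety with a dominant, generically finite morphism $\pi:U\to\Gm^n$, and put $F=K(U)$. If $U'$ denotes the normalization of $U$, then $\pi$ induces a birational morphism $\psi:U'\to Y$.

Suppose that $U$ has a Zariski dense set of $S$-integral points. Regular functions have bounded denominators on this set. After enlarging $S$, the units $u_i$ therefore take values in $O_S^\times$. The points in the normal locus of $U$ map to $Y$, and we can extract an admissible sequence from their images. We say that such a sequence \emph{comes from $U$}.

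A height-one prime $\fp$ of $\OO$ is \emph{missing} if the valuation $\ord_{\fp}$ has no center on $U$.

\begin{proposition}\label{prop:missing}
Assume that the admissible sequence comes from $U$. If a prime $p$ of $R$ lies below a missing prime $\fp$, then $N(p)=0$.
\end{proposition}

\begin{proof}
Let $E\subset Y$ be the divisor defined by $\fp=(f_1,\dots,f_s)$. No point of $U'$ maps to the generic point of $E$. Indeed, its local ring would dominate the valuation ring $\OO_{\fp}$, hence would equal it, and $\ord_{\fp}$ would have a center on $U$. Consequently some $g\in\OO\setminus\fp$ vanishes on $\psi^{-1}(E)$. Replacing $g$ by a power, we may assume that it is a section of the ideal sheaf generated by $f_1,\dots,f_s$ on $U'$.

We may take the model $\mathcal U$ to be integral. Its normalization $\mathcal U'$ is finite over it, so our points extend to $O_S$-points of $\mathcal U'$. Cover $\mathcal U'$ by finitely many affine open sets. There is a nonzero $c\in O_S$ such that, on each of them, $cg$ is a combination of $f_1,\dots,f_s$ with regular coefficients. Hence
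\[
|c\,g(x_j)|_v\le\max_i|f_i(x_j)|_v\qquad(v\notin S).
\]
This gives $N(\fp)=N(\fp+g\OO)$. The ideal $\fp+g\OO$ lies in no height-one prime, so its norm is $1$. By Proposition~\ref{prop:norm} we get $N(\fp)=0$. A second application gives $f(\fp/p)N(p)=d\,N(\fp)=0$.
\end{proof}

\subsection{The exceptional divisor over the common point}

We now prove Theorem~\ref{thm:main}. Enlarge $K$ so that the points $P$ and $Q_j$ are rational. Replace the $D_i$ by multiples, so that they are the divisors of sections $s_0,\dots,s_n$ of one line bundle. Put
\[
U=X\setminus(D_0\cup\dots\cup D_n),\qquad u_i=s_i/s_0\quad(1\le i\le n).
\]

Let $\Gamma\subset X\times\PP^n$ be the closure of the graph of $(s_0:\dots:s_n)$. It is the blow-up of the base ideal of these sections. Let $\widetilde X$ be its normalization, with projections
\[
\sigma:\widetilde X\to X,\qquad\varphi:\widetilde X\to\PP^n.
\]
Write $y_0,\dots,y_n$ for the coordinates on $\PP^n$. Let $o_j$ be the point at which all coordinates except $y_j$ vanish.

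The equations $y_is_j=y_js_i$ hold on $\Gamma$. Hence the fiber of $\Gamma$ over $o_j$ is contained in $(\bigcap_{i\ne j}D_i)\times\{o_j\}$. Let $\Omega\subset\widetilde X$ be the open set on which $\varphi$ is quasi-finite. By hypothesis,
\begin{equation}\label{eq:quasi-finite}
\Omega\text{ contains every point lying over }(P,o_j)\text{ or }(Q_j,o_j).
\end{equation}
Since $s_j(Q_j)\ne0$, the point $(Q_j,o_j)$ belongs to $\Gamma$. Thus $\Omega$ is nonempty, and $\pi=(u_1,\dots,u_n):U\to\Gm^n$ is dominant and generically finite. By Zariski's main theorem, $\Omega$ is an open subscheme of the normalization $\overline Y$ of $\PP^n$ in $F=K(X)$.

\begin{lemma}\label{lem:center}
Let $\omega$ be a real valuation of $F_0$, trivial on $K$, with center $\eta\in\PP^n$. If $\xi\in\Omega$ lies over $\eta$, then $\omega$ has an extension to $F$ with center $\xi$.
\end{lemma}

\begin{proof}
Extend $\omega$ to a Galois closure $F'$ of $F/F_0$. The center of the extension on the normalization of $\PP^n$ in $F'$ lies over $\eta$. The Galois group permutes the points over $\eta$ transitively. Some conjugate of the extension therefore has its center over $\xi\in\overline Y$. Restrict this conjugate to $F$.
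\end{proof}

The point $P$ is isolated in the base locus $\bigcap_iD_i$. The fiber of $\Gamma$ over $P$ is therefore a nonempty open and closed subset of the exceptional Cartier divisor, and it has pure dimension $n-1$. Choose a prime divisor $\widetilde E\subset\widetilde X$ with $\sigma(\widetilde E)=\{P\}$. The restriction of $\varphi$ to $\widetilde E$ is finite. Its image is thus a hypersurface
\[
\varphi(\widetilde E)=\{G=0\},
\]
where $G$ is an irreducible form of degree $\delta\ge1$. Put $p=G(1,u_1,\dots,u_n)\in R$.

Suppose that $U$ has a Zariski dense set of $S$-integral points, and take an admissible sequence coming from $U$.

\begin{lemma}\label{lem:G}
For every $v\in S$,
\[
\nu_v(p)=\delta\min\bigl(0,\nu_v(u_1),\dots,\nu_v(u_n)\bigr).
\]
\end{lemma}

\begin{proof}
Choose $j$ such that $\omega_v(y_i/y_j)\ge0$ for all $i$. Since $\nu_v$ extends $\omega_v$, the assertion is that $\omega_v(G/y_j^\delta)=0$. The valuation $\omega_v$ is monomial, so its center is the generic point $\eta$ of the coordinate subspace
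\[
T=\{y_i=0\text{ for all }i\text{ with }\omega_v(y_i/y_j)>0\}.
\]
This subspace contains $o_j$. Suppose that $\omega_v(G/y_j^\delta)>0$. Then $T\subset\varphi(\widetilde E)$. We shall find two distinct points of $\Omega$ over $\eta$.

First choose $\xi_1\in\widetilde E$ over $\eta$. Its closure lies in $\widetilde E$ and maps onto $T$, so it contains a point over $(P,o_j)$. Since $\Omega$ is open, \eqref{eq:quasi-finite} gives $\xi_1\in\Omega$.

Next choose $\widetilde Q\in\Omega$ over $(Q_j,o_j)$. By the going-down theorem for $\overline Y\to\PP^n$, there is a point $\xi_2\in\overline Y$ over $\eta$ whose closure contains $\widetilde Q$. Again $\xi_2\in\Omega$.

We have $\sigma(\xi_1)=P$, whereas the closure of $\sigma(\xi_2)$ contains $Q_j\ne P$. Thus $\xi_1\ne\xi_2$. By Lemma~\ref{lem:center}, the valuation $\omega_v$ has two distinct extensions to $F$. This contradicts Proposition~\ref{prop:unique}.
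\end{proof}

Summing Lemma~\ref{lem:G} over $v\in S$ and using \eqref{eq:product}, we obtain
\[
N(p)=\delta>0.
\]
In particular $p$ is not a unit of $R$. Hence $G$ is not a multiple of a coordinate, and $p$ is a prime of $R$. The local ring of $\widetilde E$ is a discrete valuation ring of $F$ which dominates $R_{(p)}$. It therefore equals $\OO_{\fp}$ for a prime $\fp$ above $p$. The center of $\ord_{\fp}$ on $X$ is $P\notin U$, so $\fp$ is missing. Proposition~\ref{prop:missing} now gives $N(p)=0$. This contradiction proves Theorem~\ref{thm:main}.\qed

\section{The decomposition theorem and non-proper covers}
\label{sec:covers}

We first return from limits to inequalities.

\begin{proof}[Proof of Theorem~\ref{thm:decomposition}]
The coordinate ring of $Y$ is the integral closure $\OO$ of $R$ in $K(Y)$, and $a=\Nm\fa$ for $\fa=(f_1,\dots,f_s)$. Discard the points at which $f_1\cdots f_s\,a$ vanishes. If the theorem failed for some $\varepsilon>0$, the remaining points violating the inequality would be Zariski dense. They would contain an admissible sequence, and for this sequence
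\[
\bigl|N(\fa)-N(a)/d\bigr|\ge\varepsilon.
\]
This contradicts Proposition~\ref{prop:norm}.
\end{proof}

Now let $\pi:U\to\Gm^n$ be as in Section~\ref{sec:missing}. We say that $\pi$ is \emph{non-proper along} $\{\Delta=0\}$, where $0\ne\Delta\in R$, if every prime factor of $\Delta$ lies below a missing prime. Geometrically, at least one sheet of the cover leaves $U$ over each component of this divisor.

\begin{corollary}\label{cor:nonproper}
Suppose that $\pi$ is non-proper along $\{\Delta=0\}$ and that $\Newt(\Delta)$ has dimension $n$. Then no set of $S$-integral points on $U$ is Zariski dense.
\end{corollary}

\begin{proof}
Otherwise take an admissible sequence coming from $U$. Proposition~\ref{prop:missing} gives $N(\Delta)=0$. By Proposition~\ref{prop:unique} and \eqref{eq:product}, this means that $\sum_v\omega_v(\Delta)=0$. For every exponent $e$ occurring in $\Delta$, equation \eqref{eq:balanced} then gives
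\[
\sum_{v\in S}\bigl(w_v(e)-\omega_v(\Delta)\bigr)=0.
\]
All the summands are nonnegative, so each $w_v$ is constant on $\Newt(\Delta)$. Hence $w_v=0$ for all $v\in S$. This contradicts the second identity in \eqref{eq:product}.
\end{proof}

For hypersurfaces the hypothesis can be read off from the equation.

\begin{corollary}\label{cor:equation}
Let $\Phi=A_0T^d+\dots+A_d\in K[u_1^{\pm1},\dots,u_n^{\pm1},T]$ be irreducible, with $d\ge1$. If $\Newt(A_0)$ has dimension $n$, then the solutions $(u,t)\in(O_S^\times)^n\times O_S$ of $\Phi(u,t)=0$ are not Zariski dense in the hypersurface $\{\Phi=0\}$.
\end{corollary}

\begin{proof}
Let $t\in F$ be the class of $T$, and let $t_1,\dots,t_d$ be its conjugates over $F_0$. For a prime $p$ of $R$, extend $\ord_p$ to a splitting field of $\Phi$. The coefficients of $\Phi$ have no common factor, so Gauss's lemma gives
\[
\sum_{i=1}^d\min(0,\ord_pt_i)=-\ord_pA_0.
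\]
Equivalently,
\begin{equation}\label{eq:gauss}
\Nm(\OO+t\OO)=A_0^{-1}.
\end{equation}
Thus every prime factor of $A_0$ lies below a pole of $t$. Such a pole is missing, because $t$ is regular on the hypersurface. Apply Corollary~\ref{cor:nonproper} with $\Delta=A_0$.
\end{proof}

\begin{remark}\label{rem:sharp}
The equation $(u_1-1)t=u_2-1$ has the Zariski dense set of solutions
\[
u_1=2^a,\qquad u_2=2^{ab},\qquad t=\frac{2^{ab}-1}{2^a-1}\qquad(a,b\ge1).
\]
So the condition on the Newton polytope cannot be dropped.

The same surface is the complement in $\PP^2$ of the lines $x=0$ and $z=0$ and the smooth conic $(x-z)y+z^2=0$, with $u_1=x/z$ and $t=y/z$. These three curves pass through $(0:1:0)$. Each line meets the conic at a second point, which is not on the other line. Hence all hypotheses of Theorem~\ref{thm:main} hold except the existence of one point $Q_j$, and the conclusion fails.
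\end{remark}

\begin{remark}\label{rem:general-position}
For $n+1$ hypersurfaces in $\PP^n$ with no common point, the map to $\Gm^n$ is finite and no prime is missing. If the hypersurfaces are smooth and cross normally, and $n\ge2$, then only one branch lies over each of the $n+1$ coordinate directions. These directions sum to zero. Propositions~\ref{prop:norm} and~\ref{prop:unique} therefore give no contradiction in that case.
\end{remark}

\section{Linear recurrences and the leading coefficient}
\label{sec:recurrences}

Let $\gamma_1,\dots,\gamma_n\in O_S^\times$ be multiplicatively independent. Substituting $z=k$ and $u_i=\gamma_i^k$ identifies
\[
R=K[z,u_1^{\pm1},\dots,u_n^{\pm1}]
\]
with the ring of linear recurrences over $K$ whose characteristic roots lie in the group generated by the $\gamma_i$. Any finite collection of linear recurrences of algebraic numbers reduces to this setting after enlarging $K$ and $S$ and passing to arithmetic progressions. By the Skolem--Mahler--Lech theorem, a nonzero element of $R$ vanishes at only finitely many $k$.

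\begin{corollary}\label{cor:recurrences}
Let $\Phi=A_0T^d+\dots+A_d$ be irreducible in $R[T]$, with $d\ge1$. Let $\alpha_1,\dots,\alpha_s$ be the characteristic roots of $A_0$. Suppose that for each $k$ in an infinite set of positive integers we are given $t_k\in K$ with
\[
A_0(k)\,t_k^d+\dots+A_d(k)=0.
\]
Then
\begin{equation}\label{eq:denominator}
\sum_{v\notin S}\log\max(1,|t_k|_v)=\frac kd\,h(\alpha_1:\dots:\alpha_s)+o(k).
\end{equation}
In particular, if $t_k\in O_S$ for infinitely many $k$, then $A_0(k)=c(k)\alpha_1^k$ for a polynomial $c$.
\end{corollary}

\begin{proof}
We use Section~\ref{sec:limits} with $m=1$ and $F=F_0[T]/(\Phi)$. Let $t$ be the class of $T$. There is a nonzero $q\in R$ such that $Y$ and the hypersurface $\{\Phi=0\}$ are isomorphic over $\{q\ne0\}$. For large $k$ the given solutions therefore define points of $Y(K)$.

Every nonzero element of $\OO$ divides a nonzero element of $R$. By the Skolem--Mahler--Lech theorem, our points thus form a generic sequence. Moreover,
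\[
h(\gamma_1^k,\dots,\gamma_n^k)=kH,\qquad H:=h(1:\gamma_1:\dots:\gamma_n)>0,
\]
while the coordinate $z$ has height $\log k$. Hence every subsequence has an admissible subsequence. It suffices to prove \eqref{eq:denominator} along an admissible subsequence.

Identity \eqref{eq:gauss} holds here with the same proof. Propositions~\ref{prop:norm} and~\ref{prop:unique} give
\[
-d\,N(1,t)=N(A_0)=-\sum_{v\in S}\omega_v(A_0)
=\frac1H\sum_{v\in S}\log\max_i|\alpha_i|_v .
\]
The last sum is $h(\alpha_1:\dots:\alpha_s)$, because the $\alpha_i$ are $S$-units. This proves \eqref{eq:denominator}.

If $t_k\in O_S$ infinitely often, this height vanishes. By Kronecker's theorem all the ratios $\alpha_i/\alpha_1$ are roots of unity. They lie in a torsion-free group, so $s=1$.
\end{proof}

\begin{remark}\label{rem:recurrences}
For $d=1$, the last assertion of Corollary~\ref{cor:recurrences} is the quotient theorem of Corvaja and Zannier \cite{CZ02a} over number fields. Equations of higher degree were treated under dominant root or related hypotheses in \cite{CZ02b,FH,Xiao}. Ferretti and Zannier \cite{FZ} treated them under the assumption that a solution exists for every $k$. Corollary~\ref{cor:recurrences} needs neither assumption. It reduces the study of integral solutions for infinitely many $k$ to monic equations, by the substitution $t\mapsto A_0(k)t$ with $A_0(k)=c(k)\alpha_1^k$. It does not settle the monic case.
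\end{remark}

\begin{thebibliography}{99}

\bibitem{Bombieri}
E.~Bombieri, \emph{On Weil's ``th\'eor\`eme de d\'ecomposition''}, Amer. J. Math. \textbf{105} (1983), 295--308.

\bibitem{BG}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BCZ}
Y.~Bugeaud, P.~Corvaja, and U.~Zannier, \emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. \textbf{243} (2003), 79--84.

\bibitem{CZ02a}
P.~Corvaja and U.~Zannier, \emph{Finiteness of integral values for the ratio of two linear recurrences}, Invent. Math. \textbf{149} (2002), 431--451.

\bibitem{CZ02b}
P.~Corvaja and U.~Zannier, \emph{Some new applications of the Subspace Theorem}, Compositio Math. \textbf{131} (2002), 319--340.

\bibitem{CZ04}
P.~Corvaja and U.~Zannier, \emph{On integral points on surfaces}, Ann. of Math. (2) \textbf{160} (2004), 705--726.

\bibitem{CZ05}
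P.~Corvaja and U.~Zannier, \emph{A lower bound for the height of a rational function at $S$-unit points}, Monatsh. Math. \textbf{144} (2005), 203--224.

\bibitem{CZ06}
P.~Corvaja and U.~Zannier, \emph{On the integral points on certain surfaces}, Int. Math. Res. Not. (2006).

\bibitem{Evertse}
J.-H.~Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. \textbf{53} (1984), 225--244.

\bibitem{FZ}
A.~Ferretti and U.~Zannier, \emph{Equations in the Hadamard ring of rational functions}, arXiv:math/0701772.

\bibitem{FH}
C.~Fuchs and S.~Heintze, \emph{Integral zeros of a polynomial with linear recurrences as coefficients}, arXiv:2008.10328.

\bibitem{HLX}
K.~Huang, A.~Levin, and Z.~Xiao, \emph{A new Diophantine approximation inequality on surfaces and its applications}, preprint, 2024.

\bibitem{Levin}
A.~Levin, \emph{Greatest common divisors and Vojta's conjecture for blowups of algebraic tori}, Invent. Math. \textbf{215} (2019), 493--533.

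\bibitem{RR}
A.~Robinson and P.~Roquette, \emph{On the finiteness theorem of Siegel and Mahler concerning Diophantine equations}, J. Number Theory \textbf{7} (1975), 121--176.

\bibitem{Vojta}
P.~Vojta, \emph{Diophantine Approximations and Value Distribution Theory}, Lecture Notes in Math. 1239, Springer, 1987.

\bibitem{WX}
J.~T.-Y.~Wang and Z.~Xiao, \emph{Families of unit equations and exponential Diophantine problems via integral points}, arXiv:2604.26497.

\bibitem{Xiao}
Z.~Xiao, \emph{Greatest common divisors for polynomials in almost units and applications to linear recurrence sequences}, arXiv:2110.01751.

\end{thebibliography}

\end{document}
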